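\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{oq}{Open Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\ED}{\operatorname{ED}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\env}{\operatorname{env}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dec}{\operatorname{dec}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Oh}{\widehat{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Combine}{\textsc{Combine}}

\title{Can Edit Distance Be $(1+o(1))$-Approximated\\ in Subpolynomial Time per Edit?}
\author{Claude}
\date{Autonomous unpublished manuscript}

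\begin{document}
\maketitle

\begin{abstract}
We show that it can, both when the strings change over time and when they are preprocessed separately. Let $n$ bound the lengths of the strings and let $k\ge1$ be their edit distance. We prove:
\begin{description}
\item[Dynamic strings] A $(1+o(1))$-approximation can be maintained under insertions, deletions and substitutions in both strings, in $n^{o(1)}$ amortized expected time per update, against an oblivious adversary. The best factor previously known with this update time was $n^{o(1)}$.
\item[Two preprocessed strings] After $n^{1+o(1)}$ preprocessing of each string, a $(1+o(1))$-approximation takes time $k\cdot n^{o(1)}$.
\item[One preprocessed string] After polynomial preprocessing of one string, it takes time $(n/k+k)\cdot n^{o(1)}$.
\item[Hardness] Under SETH both query times are optimal up to $n^{o(1)}$ factors. This holds for any polynomial preprocessing time, and already for approximation $1+\eps$ with an absolute constant $\eps>0$.
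\end{description}
The algorithms follow from one tool, which extends precision sampling from sums to min-plus products.
\end{abstract}

\section{Introduction}

The edit distance $\ED(X,Y)$ is the least number of insertions, deletions and substitutions that turn $X$ into $Y$. Computing it exactly takes essentially quadratic time unless the Strong Exponential Time Hypothesis (SETH) fails~\cite{BI18}. A long line of approximation algorithms~\cite{AKO10,CDGKS18,AN20,MR26} has recently led to a $(1+\eps)$-approximation in time $n^{1+o(1)}$~\cite{Ope26}.

Almost-linear time is still a lot when the same strings are compared again and again. Goldenberg, Rubinstein and Saha~\cite{GRS20} proposed to preprocess each string on its own, and showed that a distance $k$ can then be computed in time $O(k^2\log n)$. They asked for the complexity of approximation in this model when $k\ll n$, and for its complexity when only one string is preprocessed. A closely related problem is to maintain the distance while the strings are edited. For these problems the natural time bounds have been reached only with approximation factor $n^{o(1)}$~\cite{BCFN22,KMS23}.

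{\bf We reach the same time bounds with approximation factor $1+o(1)$, and we show that the resulting query times are optimal under SETH.}

\subsection*{Contributions.}
\begin{description}
\item[Dynamic edit distance] We maintain a $(1+o(1))$-approximation in $n^{o(1)}$ amortized expected time per update (Theorem~\ref{thm:dynamic}).
\item[Preprocessing both strings] We obtain query time $k\cdot n^{o(1)}$ after almost-linear preprocessing (Theorem~\ref{thm:two}).
\item[Preprocessing one string] We obtain query time $(n/k+k)\cdot n^{o(1)}$ after polynomial preprocessing (Theorem~\ref{thm:one}).
\item[Hardness of approximation] For an absolute constant $\eps>0$, SETH rules out a $(1+\eps)$-approximation with polynomial preprocessing and query time $k^{1-\delta}$ (Theorem~\ref{thm:hard}).
\end{description}
With one preprocessed string, $\Omega(n/k)$ characters of the other must be read, since a string with $k$ ones has to be told from a string with $2k$ ones. So the last three results settle the query time in Open Questions~1 and~2 of~\cite{GRS20} for approximation schemes, up to $n^{o(1)}$ factors.

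\subsection*{More context on our results}

\begin{table}[ht]
\centering
\caption{Edit distance of dynamic and preprocessed strings. Times omit $n^{o(1)}$ factors.}
\begin{tabular}{|l|l|l|l|}
\hline
Setting & Source & Factor & Update or query time\\ \hline
Dynamic & \cite{GK25} & exact & $k$\\
 & \cite{KMS23} with \cite{Ope26} & $1+\eps$ & $\sqrt n$\\
 & \cite{KMS23} & $n^{o(1)}$ & $1$\\
 & {\bf This paper} & $1+o(1)$ & $1$\\ \hline
Both preprocessed & \cite{GRS20} & exact & $k^2$\\
 & \cite{BCFN22} & $n^{o(1)}$ & $k$\\
 & {\bf This paper} & $1+o(1)$ & $k$\\ \hline
One preprocessed & \cite{BCR20} & $O(k)$ & $n/k$\\
 & \cite{BCFN22} & $n^{o(1)}$ & $n/k+k$\\
 & {\bf This paper} & $1+o(1)$ & $n/k+k$\\ \hline
\end{tabular}
\end{table}

The $\sqrt n$ entry comes from inserting~\cite{Ope26} into the periodic recomputation scheme described in~\cite{KMS23}. In the last row our preprocessing is polynomial, whereas that of~\cite{BCR20,BCFN22} is almost linear.

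\paragraph{Precision sampling}
The algorithms of~\cite{BCFN22,KMS23} rest on the precision sampling lemma of Andoni, Krauthgamer and Onak~\cite{AKO10}. It recovers a sum from crude estimates of its terms. The precision of each term is drawn before any data is seen, so the estimates can be stored and reused. But edit distance composes by min-plus products, and replacing these by sums is what costs a large approximation factor. Theorem~\ref{thm:psl} gives data-independent precisions for the min-plus product itself.

\paragraph{The static approximation scheme}
Our proof of Theorem~\ref{thm:psl} owes its outline to~\cite{Ope26}, which is in turn related to the multiscale analysis of~\cite{MR26}. From~\cite{Ope26} we take four ideas: refine a coarse estimate in passes; predict a narrow band for the alignment from prefix costs; choose inside the band by online learning; and count dependencies on earlier rounds separately from dependencies on the current round. We use none of its theorems. What is new is that our recursion is deterministic and continuous, and all sampling is moved into a separate, data-independent evaluation procedure. That procedure uses multilevel debiasing~\cite{RG15}, which has been applied to nested expectations in~\cite{SW23}.

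\paragraph{Data structures and hardness}
Storing comparisons of a string with itself is an idea of~\cite{BCFN22,KMS23}. Our count of the entries touched by an edit follows~\cite{KMS23}, and greedy parsing appears in~\cite{BCR20}. The lower bound of~\cite{GRS20} concerns exact computation. Ours builds on distributed PCPs~\cite{AW09,ARW17}, with the prover's messages encoded as shifts of the alignment.

\subsection{Open problems}
\begin{oq}
Can the dynamic algorithm be made to work against an adaptive adversary?
\end{oq}
\begin{oq}
Can the preprocessing in Theorem~\ref{thm:one} be made almost linear? Can the query time in Theorem~\ref{thm:two} be made $k^{1+o(1)}\log^{O(1)}n$?
\end{oq}

\subsection{Conventions}
The length bound $n$ is known and exceeds a large constant. Characters are integers of size $n^{O(1)}$, and $\log$ is binary. ``With high probability'' (w.h.p.) means probability $1-n^{-C}$ for a constant $C$ of our choice. An \emph{accurate estimate} is an integer between $\ED(X,Y)$ and $(1+(\log n)^{-1/100})\ED(X,Y)$. The notation $\Oh(\cdot)$ hides a factor $n^{O(\log\log\log n/\log\log n)}$. Our bounds are purely asymptotic.

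Let $M$ be the least integer with $M^{30}\log^2M\ge 8\log n$, and put
\[ S=M^{30},\qquad T=M^{28},\qquad B=M^S,\qquad \theta=1-1/\log M. \]
Then $\log M=\Theta(\log\log n)$ and $B=n^{(8+o(1))/\log M}$, so $B^{O(1)}=\Oh(1)$.

\section{Precision Sampling for Min-Plus Products}\label{sec:psl}

Fix a set of diagonals $P=\{-L,\dots,L\}$. A \emph{state} is a pair $s=(p,q)\in P^2$, and $\|s-s'\|$ is the $\ell_1$ distance. A \emph{table} is a function $f:P^2\to\mathbb R_{\ge0}$. The product of two tables is
\[ (f\otimes g)(p,q)=\min_{z\in P}\,\bigl(f(p,z)+g(z,q)\bigr). \]
A table is \emph{regular} if it is $1$-Lipschitz and $f(p,q)\ge|p-q|$. Products of regular tables are regular, and $I(p,q)=|p-q|$ is an identity for them. The \emph{envelope} $\env f=I\otimes f\otimes I$ is the largest $1$-Lipschitz table below $f$.

\begin{theorem}[Min-plus precision sampling]\label{thm:psl}
There is a randomized $B^{O(1)}$-time algorithm, whose coins alone determine numbers $u_1,\dots,u_B\in(0,1]$ with
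\[ \E[1/u_i]\le\Gamma:=(\log M)^{O(S)}=B^{o(1)}, \]
for which the following holds. Let $w_1,\dots,w_B$ be regular tables with integer entries at most $B^2$, let $c=w_1\otimes\dots\otimes w_B$, and let $\tau\in[1/B,B^2]$. For each $i$ and each power of two $1\le\kappa\le\max(1,\tau)$, let $w_i^\kappa$ be an integer table with $\|w_i^\kappa-w_i\|_\infty<\kappa$. Suppose all these are fixed independently of the coins. Then the algorithm reads only tables $w_i^\kappa$ with $\kappa\ge\tau u_i$, and w.h.p.\ outputs a table $c'$ with
\[ c\le c'\le(1+O(1/M))\,c+\tau. \]
\end{theorem}

\subsection{High Level Description}
Place $w_1,\dots,w_B$ at the leaves of a complete $M$-ary tree of height $S$. The children of a node $v$ are $v_1,\dots,v_M$, and $c_v$ is the product of the leaves below $v$. We define a deterministic recursion that approximates every $c_v$. Its tables are divided into stages, and they depend on each other in two ways.

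A table may be a minimum of $M^{O(1)}$ averages of its children's tables from the same stage. Such a step multiplies the price of estimation by only $(\log M)^{O(1)}$, so we can afford one at each of the $S$ levels. A table may also depend on earlier stages in a much more general way. Such a step multiplies the price by $M^{O(1)}$, but there are only $O(T)=O(S/M^2)$ stages.

Subsection~\ref{sub:est} sets up the estimators. Subsection~\ref{sub:coarse} gives a coarse approximation, and Subsection~\ref{sub:refine} refines it.

\subsection{Estimating tables}\label{sub:est}

A random number $\tilde x\ge0$ estimates $x\ge0$ with \emph{precision} $\tau$ if $\E(\sqrt{\tilde x}-\sqrt x)^2\le\tau$. For a table we require this of each entry. We call $|\sqrt{\tilde x}-\sqrt x|$ the \emph{root error}.

A procedure that is asked for precision $\tau$ accesses the leaves by \emph{requests} $(i,\tau')$ with $\tau'\le\tau$. The reply is $w_i^\kappa$, for the largest power of two $\kappa\le\max(1,\tau')$. It is within $\tau'$ of $w_i$, so it has precision $\tau'$. In all our procedures the pattern of recursive calls, including the pairs $(i,\tau'/\tau)$, is determined by the coins alone. The \emph{price} of a procedure is
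\[ \max_i\ \E\sum_{\text{requests }(i,\tau')}(\tau/\tau')^\theta . \]
A table has price $K$ if it can be estimated with any precision at price at most $K$, using only leaves below its node. A leaf has price $1$. Running a subroutine with precision $\tau/x$, for $x\ge 1$, multiplies its price by at most $x$.

We use one elementary fact repeatedly. It is the triangle inequality for the Euclidean norm.
\begin{quote}
$(*)$ Let $g$ be a minimum of expressions, each a sum of at most $m$ nonnegative inputs and a nonnegative constant. If every input has root error at most $\xi$, then $g$ has root error at most $\sqrt m\,\xi$.
\end{quote}

\begin{lemma}[Medians]\label{lem:median}
Take the coordinatewise median of $r$ independent estimates of a vector, each of precision $\tau$, with $r$ odd. The largest root error $\xi$ among any $N$ fixed coordinates satisfies $\Pr[\xi>y\sqrt\tau]\le N(2/y)^r$ for $y\ge2$. If $r\ge\log N+5$, then $\E\xi^2=O(\tau)$ and $\E\xi^4=O(\tau^2)$.
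\end{lemma}
\begin{proof}
In a given coordinate, each estimate has root error above $y\sqrt\tau$ with probability at most $y^{-2}$. Half of them do so with probability at most $2^ry^{-r}$. For the moments, integrate the bound $(2/y)^5$, which holds for $y\ge4$.
\end{proof}

We write $\ip{\pi}{f}$ for the average of $f$ under a distribution $\pi$. The point of the next lemma is that summing over $M$ children does not cost a factor $M$.

\begin{lemma}[Sums]\label{lem:sum}
Let $f_1,\dots,f_M$ be tables of price $K$ at the children of a node. At price $K(\log M)^{O(1)}$ we can produce random real functions $\hat f_1,\dots,\hat f_M$ such that, for any fixed distributions $\pi_1,\dots,\pi_M$ on states, $\max(0,\sum_i\ip{\pi_i}{\hat f_i})$ estimates $F=\sum_i\ip{\pi_i}{f_i}$ with precision $\tau$.
\end{lemma}
\begin{proof}
We treat the children independently. Consider one child, and let $x$ be an entry of its table.

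Take the median $\tilde x$ of $r=\log M+O(1)$ estimates of precision $\tau$, where $r\ge\log M+5$. Let $\xi$ be its root error. Put $g=\tilde x$ if $\tilde x>25\tau$, and $g=0$ otherwise. We claim
\begin{equation}\label{eq:thr}
\E(g-x)^2=O(\tau x+\tau^2/M).
\end{equation}
If $g=0$, then $x\le50\tau+2\xi^2$, so $(g-x)^2\le x(50\tau+2\xi^2)$. Otherwise $(g-x)^2\le8\xi^2x+2\xi^4$. Only the term $\xi^4$ needs attention. If $x\ge\tau$, its expectation is $O(\tau x)$. If $x<\tau$, then $g\ne0$ forces $\xi>4\sqrt\tau$. For $y\ge4$ we have $\Pr[\xi>y\sqrt\tau]\le(2/y)^5/M$, so the term contributes $O(\tau^2/M)$. This proves~\eqref{eq:thr}.

Next we remove the bias. Let $g_j,g_j'$ be independent tables built in this way with precision $\tau2^{-j}$. Let $b_j$ be independent bits with $\Pr[b_j=1]=P_j:=2^{-j(1+\theta)/2}$. Define
\[ \hat f=g_0+\sum_{j\ge1}\frac{b_j}{P_j}\,(g_j-g'_{j-1}), \]
computing only the terms with $b_j=1$. By~\eqref{eq:thr} the series converges absolutely in $L_1$ and the expectations telescope, so $\E\hat f=f$. The terms are independent, and
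\[ \sum_j 2^{-j}/P_j=\sum_jP_j2^{j\theta}=\sum_j2^{-j(1-\theta)/2}=O(\log M). \]
Hence an entry has variance $O(\log M)(\tau x+\tau^2/M)$, and the price is $O(K\log^2M)$. After dividing $\tau$ by $O(\log M)$, the variance is at most $\tau x+\tau^2/M$.

By Jensen's inequality within each child and independence across children, $\hat F=\sum_i\ip{\pi_i}{\hat f_i}$ satisfies $\E(\hat F-F)^2\le\tau F+\tau^2$. The squared root error of $\max(0,\hat F)$ is at most both $(\hat F-F)^2/F$ and $|\hat F-F|$. Use the first bound if $F\ge\tau$ and the second otherwise. This gives precision $2\tau$, so it remains to halve $\tau$.
\end{proof}

\subsection{A coarse approximation}\label{sub:coarse}

An \emph{$\alpha$-approximation} is a family of tables with $c_v\le Z_v\le\alpha c_v$ at every node, and $Z_v=c_v$ at the leaves. We start from a variant of the tree distance of~\cite{AKO10}. Let $N(p)$ be the set of points $p+a2^j\in P$ with integers $|a|\le4M$ and $j\ge0$. At internal nodes put
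\begin{equation}\label{eq:seed}
Z_v(p,q)=|p-q|+\min_{p'\in N(p)}\Bigl(2|p-p'|+\sum_iZ_{v_i}(p',p')\Bigr).
\end{equation}

\begin{lemma}\label{lem:seed}
This family is an $M^{32}$-approximation.
\end{lemma}
\begin{proof}
The bound $Z_v\ge c_v$ follows by induction, since $c_v$ is $1$-Lipschitz. For the upper bound we show, by induction on the height $h$, that for all $p,p^*,q^*$,
\[ Z_v(p,p)\le4|p-p^*|+(4Mh+2)\,c_v(p^*,q^*). \]
At a leaf this follows from regularity. Otherwise, choose $p'\in N(p)$ between $p$ and $p^*$ with $|p'-p^*|\le|p-p^*|/(2M)$. Let $p^*=p_0,\dots,p_M=q^*$ attain $C=c_v(p^*,q^*)$. Then $|p_i-p^*|\le C$ for all $i$. Applying the hypothesis to $v_i$ with the state $(p_{i-1},p_i)$ gives
\[ Z_v(p,p)\le2|p-p^*|+4M(|p'-p^*|+C)+(4M(h-1)+2)C, \]
which is within the claimed bound. Taking $p=p^*$ yields $Z_v\le(4MS+3)c_v$.
\end{proof}

\subsection{Refining an approximation}\label{sub:refine}

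We need a version of optimistic exponential weights~\cite{RS13,SL14} for losses that only decrease. The \emph{oscillation} of a function is its maximum minus its minimum.

\begin{lemma}[Learning decreasing losses]\label{lem:learn}
Let $Q^0\ge Q^1\ge\dots\ge Q^T\ge0$ be functions on a finite set $\cA$, each of oscillation at most $\delta$. Let $0<\gamma<1$ and $\eta=\gamma/(2\delta)$, and define distributions
\begin{equation}\label{eq:hedge}
\pi^t(a)\propto e^{-\eta H^t(a)},\qquad H^t=\sum_{j=1}^{t-1}Q^j+(1-\gamma)Q^{t-1}.
\end{equation}
Then for every $a^*\in\cA$,
\[ \sum_{t=1}^T\ip{\pi^t}{Q^t}\le\sum_{t=1}^TQ^t(a^*)+\frac{\ln|\cA|}{\eta}+\gamma\max Q^0. \]
\end{lemma}
\begin{proof}
Let $\Phi(G)=-\frac1\eta\ln\bigl(\frac1{|\cA|}\sum_ae^{-\eta G(a)}\bigr)$. For every function $x$ we have $\Phi(H^t-x)=\Phi(H^t)-\frac1\eta\ln\ip{\pi^t}{e^{\eta x}}$. Put $G^t=\sum_{j=1}^tQ^j-\gamma Q^t$ and $\Delta=Q^{t-1}-Q^t$.

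Since $G^{t-1}=H^t-Q^{t-1}$, Jensen's inequality gives $\Phi(G^{t-1})\le\Phi(H^t)-\ip{\pi^t}{Q^{t-1}}$.

Also $G^t=H^t-(1-\gamma)\Delta$. The function $y=\eta(\Delta-\min\Delta)$ takes values in $[0,\gamma]$, where $e^{(1-\gamma)y}\le1+y$. As $\min\Delta\ge0$, it follows that $\ln\ip{\pi^t}{e^{\eta(1-\gamma)\Delta}}\le\eta\ip{\pi^t}{\Delta}$. Hence $\Phi(G^t)\ge\Phi(H^t)-\ip{\pi^t}{\Delta}$.

Subtracting, $\Phi(G^t)-\Phi(G^{t-1})\ge\ip{\pi^t}{Q^t}$. Now sum over $t$, and use $\Phi(G^T)\le G^T(a^*)+\ln|\cA|/\eta$ and $\Phi(G^0)\ge-\gamma\max Q^0$.
\end{proof}

Let $(Z_v)$ be an $\alpha$-approximation with $\alpha\le M^{32}$. One \emph{pass} defines tables $V_v^0,\dots,V_v^T$ at every node. At a leaf they all equal $c_v$. At an internal node they are defined in four steps.

\subsubsection*{A: Cost proxies}
If the height of $v$ is a multiple of $T$, put $U_v=\env Z_v$. Otherwise put $U_v=U_{v_1}\otimes\dots\otimes U_{v_M}$. These tables are regular, and $c_v\le U_v\le\alpha c_v$. Write $U_{v,i}=U_{v_1}\otimes\dots\otimes U_{v_i}$, and set $V^0_v=U_v$.

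\subsubsection*{B: Options and routes}
For a power of two $1\le R\le B^4$, let $G_R$ be the set of multiples of $\lceil R/M^{40}\rceil$ in $P$. Every point of $P$ is within $R/M^{40}$ of $G_R$. An \emph{option} $o=(R,s',\sigma)$ consists of such a scale $R$, a state $s'=(p,q)\in G_R^2$, and a slope $\sigma\in M^{-40}\mathbb Z$ with $|\sigma|\le1-1/M$.

A \emph{route} of $o$ is a sequence $a\in G_R^{M+1}$ with $a_0=p$, $a_M=q$, and $|a_i-p|\le2R$ for $0<i<M$. The set $\cA_o$ of routes has size $M^{O(M)}$. The loss of a route in round $t$ is
\[ Q^t(a)=\sum_{i=1}^MV^t_{v_i}(a_{i-1},a_i). \]

\subsubsection*{C: Choosing a route}
We look for routes that change diagonal at rate $\sigma$ per unit of cost. For a route $z$ put
\[ \res(z)=\max_{0<i<M}\bigl|z_i-p-\sigma U_{v,i}(p,z_i)\bigr|, \]
and let $\lambda$ be the distribution on $\cA_o$ with $\lambda(z)\propto\exp(-M^{20}\res(z)/R)$. The \emph{band} of $z$ is the set of routes $a$ with $\|a-z\|_\infty\le R/M^9$. Let $\pi_z^t$ be the distribution~\eqref{eq:hedge} on this band, with $\gamma=M^{-3}$ and $\delta=8R/M^8$. Put $\pi^t_o=\sum_z\lambda(z)\pi_z^t$. This distribution depends only on the proxies and on rounds before $t$.

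\subsubsection*{D: The recursion}
For $1\le t\le T$ put
\begin{align}
F^t_o(s)&=\ip{\pi^t_o}{Q^t}+\|s-s'\|+R/M^{40}+\max(0,U_v(s)-R),\label{eq:option}\\
V^t_v(s)&=\min\Bigl\{V_v^{t-1}(s),\ \ (V^{t-1}_{v_1}\otimes\dots\otimes V^{t-1}_{v_M})(s),\ \ \min_oF^t_o(s)\Bigr\}.\label{eq:rec}
\end{align}
By induction, $c_v\le V^t_v\le V^{t-1}_v\le U_v$. Indeed, every route of $o$ has loss at least $c_v(s')$, so $F^t_o(s)\ge c_v(s)$. Also by induction, $V^t_v$ is $2$-Lipschitz. Hence $Q^t$ has oscillation at most $\delta$ on a band, and at most $16MR$ on $\cA_o$.

An option with $\|s-s'\|\ge R$ has $F_o^t(s)\ge U_v(s)$ and can be dropped from~\eqref{eq:rec}. This leaves $M^{O(1)}$ options for each state, because $\log B=M^{O(1)}$.

\begin{lemma}[Approximation]\label{lem:approx}
The family $(V^T_v)$ is a $(1+O(\alpha/M))$-approximation.
\end{lemma}
\begin{proof}
Fix a node $v_0$, a state, and a sequence of diagonals that attains $c_{v_0}$ at this state. This assigns a state $s_v=(p_v,q_v)$ to every node $v$ in the subtree of $v_0$. Put
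\[ m_v=\alpha c_v(s_v),\qquad x_v=U_v(s_v),\qquad d_v=q_v-p_v,\qquad m=m_{v_0}. \]
We call $m_v$ the \emph{mass} of $v$. We have $|d_v|\le x_v\le m_v$, and both $m_v$ and $d_v$ are additive over children. We may assume $m>0$. For internal $v$ of positive mass put
\[ e_v=\sum_i\Bigl(\Bigl|x_{v_i}-\frac{m_{v_i}}{m_v}x_v\Bigr|+\Bigl|d_{v_i}-\frac{m_{v_i}}{m_v}d_v\Bigr|\Bigr). \]

We first bound $\sum_ve_v$. Walk down from $v_0$, moving from $v$ to $v_i$ with probability $m_{v_i}/m_v$. Then $\sum_ve_v/m$ is the expected total variation of the two processes $d_v/m_v$ and $x_v/m_v$. The first is a martingale in $[-1,1]$. The second lies in $[0,1]$ and is a submartingale, except on the at most $S/T$ steps that leave a height divisible by $T$. On a run of at most $T$ steps between these exceptions, the expected squared increments of either process sum to at most $1$. So its expected variation on the run is at most $\sqrt T$. Therefore
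\[ \sum_ve_v=O(mS/\sqrt T)=O(mS/M^{14}). \]

Call $v$ \emph{settled} if it is a leaf or $|d_v|\ge(1-1/M)x_v$. Call any other node \emph{rough} if its height is divisible by $T$ or $e_v>m_v/M^{11}$, and \emph{smooth} otherwise. The rough nodes have total mass $O(mS/M^3)$. We now bound
\[ \mathcal E_v=\sum_{t=1}^T\bigl(V_v^t(s_v)-c_v(s_v)\bigr). \]

\textbf{Case 1: $v$ is settled.} At a leaf $\mathcal E_v=0$. Otherwise each term is at most $x_v-|d_v|$. So $\mathcal E_v\le Tm_v/M$.

\textbf{Case 2: $v$ is rough.} The second expression in~\eqref{eq:rec} gives $V_v^t(s_v)\le\sum_iV^{t-1}_{v_i}(s_{v_i})$. Sum over $t$ and use $\sum_iV^0_{v_i}(s_{v_i})\le m_v$. This gives $\mathcal E_v\le\sum_i\mathcal E_{v_i}+m_v$.

\textbf{Case 3: $v$ is smooth.} Here $c_v(s_v)$ is a positive integer at most $B^3$, so there is a scale $R$ with $m_v\le R<2m_v$. Let $p_0,\dots,p_M$ be the diagonals of the fixed sequence at the boundaries of the children. Round them to $G_R$, obtaining $a^*$. Round $d_v/x_v$ toward zero, obtaining a slope $\sigma$. Then $a^*$ is a route of the option $o=(R,(a^*_0,a^*_M),\sigma)$.

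Let $\phi_i=\sum_{j\le i}m_{v_j}/m_v$. Since $U_v$ is the product of its children's proxies,
\[ x_v-\sum_{j>i}x_{v_j}\le U_{v,i}(p_0,p_i)\le\sum_{j\le i}x_{v_j}. \]
Hence $|U_{v,i}(p_0,p_i)-\phi_ix_v|+|p_i-p_0-\phi_id_v|\le e_v$. Allowing for the roundings, $\res(a^*)\le2R/M^{11}$.

It follows that a route $z$ drawn from $\lambda$ has $\res(z)\le3R/M^{11}$, except with probability $|\cA_o|e^{-M^9}\le M^{-40}$. The function $y\mapsto y-a^*_0-\sigma U_{v,i}(a^*_0,y)$ increases with slope at least $1/M$. So any such $z$ has $\|z-a^*\|_\infty\le5R/M^{10}$, and its band contains $a^*$. On this band $Q^0=O(R)$, and Lemma~\ref{lem:learn} gives
\[ \sum_t\ip{\pi_z^t}{Q^t}-\sum_tQ^t(a^*)\le O(M\log M)\cdot\frac{16R}{M^5}+O(R/M^3)=O(R/M^3). \]
The exceptional $z$ contribute at most $M^{-40}\cdot T\cdot16MR$ to the average over $\lambda$. The last term of~\eqref{eq:option} vanishes at $s_v$. Its two middle terms, and the rounding of the $p_i$, cost $O(R/M^{39})$ per round. Altogether $\mathcal E_v\le\sum_i\mathcal E_{v_i}+O(m_v/M^3)$.

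Unroll these bounds from $v_0$, stopping at settled nodes. The nodes where we stop have total mass at most $m$, and the smooth nodes have total mass at most $mS$. So $\mathcal E_{v_0}\le Tm/M+O(mS/M^3)=O(Tm/M)$. The last of the $T$ terms of $\mathcal E_{v_0}$ is the smallest, so it is $O(m/M)$.
\end{proof}

\begin{lemma}[Price of a round]\label{lem:price}
Suppose that the tables $V^t_{v_i}$ have price $K$. Suppose that $U_v$, $V_v^{t-1}$ and all $V^j_{v_i}$ with $0\le j<t$ have price $K'$. Then $V_v^t$ has price $K(\log M)^{O(1)}+K'M^{O(1)}$.
\end{lemma}
\begin{proof}
First estimate all the tables of price $K'$, by medians of $O(\log B)$ runs with precision $\tau/M^C$ for a large constant $C$. Let $\xi$ be the largest root error in any of their $B^{O(1)}$ entries. Then $\E\xi^2=O(\tau/M^C)$. By $(*)$ we obtain the tables $U_{v,i}$, and the first two expressions in~\eqref{eq:rec}, with root error at most $\sqrt M\xi$.

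Carry out Step C with these estimates, obtaining distributions $\tilde\pi_o^t$. Fix $s$ and $o$, and let $F=F_o^t(s)$. Let $F'$ be the value of~\eqref{eq:option} with $\tilde\pi^t_o$ and the estimate of $U_v(s)$, but with the true $Q^t$. We claim that $|\sqrt{F'}-\sqrt F|\le M^{O(1)}\xi$.

Some route $a$ has $\sum_ic_{v_i}(a_{i-1},a_i)\le F$. So for every route this sum is at most $F+O(MR)$, which is $M^{O(1)}F$ because $F\ge R/M^{40}$. Also $c_v(s)\le F$ and $\alpha\le M^{32}$. Thus $U_v(s)$, and every entry used in Step C, is at most $M^{O(1)}F$. The absolute errors of these entries are therefore at most $M^{O(1)}(\xi\sqrt F+\xi^2)$.

Changing the exponents of an exponential-weights distribution by at most $y$ changes it by at most $2y$ in $\ell_1$. Hence $\|\tilde\pi_o^t-\pi_o^t\|_1\le M^{O(1)}(\xi\sqrt F+\xi^2)/R$. As $Q^t$ has oscillation $O(MR)$ on $\cA_o$, we get
\[ |F'-F|\le M^{O(1)}(\xi\sqrt F+\xi^2). \]
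The claim follows on dividing by $\sqrt F$ if $F\ge\xi^2$, and on taking square roots otherwise.

Now condition on these estimates. Each $\ip{\tilde\pi^t_o}{Q^t}$ is a sum of averages of the tables $V_{v_i}^t$. One run of Lemma~\ref{lem:sum} estimates all these sums. Take medians of $O(\log M)$ runs and evaluate~\eqref{eq:rec}, using for each state only its $M^{O(1)}$ remaining options. By Lemma~\ref{lem:median} and $(*)$ the result has precision $O(\tau)$. Rescale $\tau$.
\end{proof}

\subsubsection*{Completing the proof of Theorem~\ref{thm:psl}}
Start from~\eqref{eq:seed} and perform $33$ passes. By Lemmas~\ref{lem:seed} and~\ref{lem:approx}, the final table $f$ at the root satisfies $c\le f\le(1+O(1/M))c$.

\paragraph{Price:}
Give the tables~\eqref{eq:seed} stage $0$. In a pass that starts from stage $j$, give $U_v$ stage $j+1+(h\bmod T)$, where $h$ is the height of $v$. Give $V^t_v$ stage $j+T+t$ for $t\ge1$. The last stage is $66T$.

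Let $K(h,j)$ be the largest price among tables of height at most $h$ and stage at most $j$. Then $K(0,j)=1$ and
\[ K(h,j)\le a\,K(h-1,j)+A\,K(h,j-1),\qquad a=(\log M)^{O(1)},\quad A=M^{O(1)}, \]
with no second term for $j=0$. For~\eqref{eq:seed} this follows from Lemmas~\ref{lem:median} and~\ref{lem:sum}, as $|N(p)|=M^{O(1)}$. For $U_v$ it follows from Lemma~\ref{lem:median} and $(*)$. For $V^t_v$ it is Lemma~\ref{lem:price}. By induction $K(h,j)\le(2a)^h(2A)^j$. So $f$ has price $K=(\log M)^{O(S)}$.

\paragraph{Approximation and time:}
Estimate $f$ with precision $\tau_0=\tau/(128M)$. Each request contributes at least $1$ to the price, so there are at most $BK$ requests in expectation. Each call leads to a request, and the recursion has depth $O(S)$. So there are $B^{O(1)}$ calls in expectation, each with $B^{O(1)}$ work. Abort the run if the number of calls exceeds $16$ times this bound.

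With probability at least $7/8$ the run finishes and a given entry has root error at most $4\sqrt{\tau_0}$. The median $\tilde f$ of $O(\log n)$ runs has this property in all entries w.h.p. Output $c'=(\sqrt{\tilde f}+4\sqrt{\tau_0})^2$. Then $f\le c'\le(1+1/M)f+\tau$.

\paragraph{Precisions:}
Let $u_i$ be the smallest ratio $\tau'/(2\tau)$ among the requests $(i,\tau')$ of all runs, clipped to $[B^{-2},1]$. A table that is read has $\kappa\ge\max(1,\tau'/2)\ge\tau u_i$. Finally,
\[ \E[1/u_i]\le B^{2(1-\theta)}\,\E[u_i^{-\theta}]\le4^S\cdot O(M\log n)\cdot K=(\log M)^{O(S)}. \]
This proves the theorem. \qed

\begin{remark}[Finite precision]
The distributions $\tilde\pi^t_o$ are used only as approximations, so they may be rounded to rational ones. An estimate of precision $\tau$ may be rounded to a multiple of $\tau$, and $P_j$ to a power of two, changing only constants. Omitting the terms $j>B$ in Lemma~\ref{lem:sum} affects a run with probability $B^{O(1)}2^{-B/2}$. So $B^{O(1)}$ coins and rationals of $B^{O(1)}$ bits suffice.
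\end{remark}

\section{Preprocessing Both Strings}\label{sec:two}

\begin{theorem}[Two preprocessed strings]\label{thm:two}
Strings of length at most $n$ can be preprocessed separately, in expected time $\Oh(n)$ each, so that for any two of them an accurate estimate can be computed w.h.p.\ in expected time $\Oh(1+\ED(X,Y))$.
\end{theorem}

As in~\cite{GRS20}, the strings share a random fingerprint function. We first reduce to a fixed threshold. For a power of two $k\le4n$, a \emph{$k$-estimate} is a number $E_k$ within $k/\sqrt M$ of $\min(k,\ED(X,Y))$.

\begin{claim}\label{claim:thr}
If $k\ge2\ED(X,Y)$, then $E_k\le3k/4$. If $E_k\le3k/4$, and either $k=1$ or $E_{k/2}>3k/8$, then $\lfloor E_k+k/\sqrt M\rfloor$ is an accurate estimate and $k=\Theta(1+\ED(X,Y))$.
\end{claim}
\begin{proof}
The first part is immediate. In the second part $\ED(X,Y)<k$, so the output lies between $\ED(X,Y)$ and $\ED(X,Y)+2k/\sqrt M$. If $k=1$ it is zero. Otherwise $\ED(X,Y)\ge k/4$, and $8/\sqrt M\le(\log n)^{-1/100}$.
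\end{proof}

\subsection{Decomposition into a tree}

Append $n$ copies of a new symbol to both strings. This preserves their distance, and we keep the names $X$ and $Y$. When a string $Z$ serves as the \emph{text}, we surround it by copies of another new symbol. For integers $a,b$ put
\[ \cost_Z(x;a,b)=\begin{cases}\ED(x,Z[a..b))&\text{if }a\le b,\\ |x|+a-b&\text{otherwise.}\end{cases} \]
This function is $1$-Lipschitz in $(a,b)$, is at least $\bigl|b-a-|x|\bigr|$, and is within $|x|$ of $|b-a|$. Moreover,
\begin{equation}\label{eq:split}
\cost_Z(xx';a,b)=\min_{m\in\mathbb Z}\bigl(\cost_Z(x;a,m)+\cost_Z(x';m,b)\bigr).
\end{equation}
This is the usual splitting of an alignment. By the Lipschitz property, $m<a$ is no better than $m=a$, and $m>b$ is no better than $m=b$.

Let $\beta=\lfloor B/3\rfloor$, and let $D$ be least with $\beta^D\ge2n$. Then $D\le(\log M)/8+2$. We build a tree of height $D$ over $X$. A node $v$ of height $h$ represents a fragment $X_v$ that starts at position $\ell_v$. Its children cut $X_v$ into the fewest nearly equal parts of length at most $\beta^{h-1}$. The leaves are single characters. We will use only two properties: degrees are at most $B$, and $|X_v|=\Theta(\beta^h)$ below the root. Each internal node stores its own independent coins for Theorem~\ref{thm:psl}, and uses them in all its computations.

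A \emph{question} is a tuple $(v,R,a,b)$, where the scale $R\ge1$ is a power of two. Its value is $\min(R,\cost_Z(X_v;a,b))$. An answer at height $h$ is \emph{correct} if it is within $\eps_hR$ of the value. Here $\eps_h=C_010^h/M$ for a large constant $C_0$, so $\eps_D\le1/(2\sqrt M)$.

A question is \emph{trivial} if $a>b$, or $\bigl|b-a-|X_v|\bigr|\ge R$, or $R\ge M|X_v|$. We answer it within $R/M$ from the lengths alone. A nontrivial question at a leaf involves at most $M$ characters of the text, and we answer it exactly. The next lemma covers the remaining questions. We write \Combine\ for the procedure that handles all three cases.

\begin{lemma}[Combining children]\label{lem:combine}
A question $(v,R,a,b)$ at height $h$ can be answered in time $B^{O(1)}$, by asking questions $(v_i,R',a',b')$ at the children of $v$ with
\[ Ru_i/(2M)\le R'\le4R\qquad\text{and}\qquad|a'-\ell_{v_i}|\le|a-\ell_v|+R. \]
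Suppose that correct answers to these questions, and to the corresponding ones at all smaller scales, are fixed independently of the coins of $v$. Then w.h.p.\ the error is at most $(\eps_h-2/M)R$.
\end{lemma}
\begin{proof}
Let $\rho$ be the largest power of two at most $\max(1,R/(BM))$, and put $L=R/\rho\le2BM$. Rounding an integer to a multiple of $\rho$ changes it by at most $\rho':=R/(BM)$. Let $o_i$ be the total length of the first $i$ children. For $|p|,|q|\le L$ put
\[ c_i(p,q)=\cost_Z(X_{v_i};\ a+o_{i-1}+\rho p,\ a+o_i+\rho q). \]
The table $c_i/\rho$ is regular.

For each scale $R'\in[\rho,4R]$, let $E$ be the answer to the question about $c_i(p,q)$. If $E\le3R'/4$, it yields the \emph{candidate} $\lceil\lfloor E+\eps_{h-1}R'\rfloor/\rho\rceil$, which lies between $c_i(p,q)/\rho$ and $R'/\rho$. Give each state its smallest candidate, or $4L$ if it has none. Let $w_i$ be the envelope of this table. Then $\min(c_i/\rho,4L)\le w_i\le4L$, so $w_i$ is regular.

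Put $\tau=L/M$. Define $w_i^\kappa$ like $w_i$, using only the scales $R'\ge\kappa\rho/2$. If a smaller scale yields a candidate at some state, then $c_i\le\kappa\rho/4$ there. In that case the scale $\kappa\rho/2$ yields a candidate at most $\kappa/2$. So $\|w_i^\kappa-w_i\|_\infty<\kappa$.

Pad the list with copies of $I$ and apply Theorem~\ref{thm:psl}. Only scales $R'\ge\tau u_i\rho/2=Ru_i/(2M)$ are read. Let $q^*$ be $(b-a-|X_v|)/\rho$ rounded toward zero. We answer $\min(R,\rho\,c'(0,q^*))$.

Let $C=\cost_Z(X_v;a,b)$ and $W=(w_1\otimes\dots\otimes w_B)(0,q^*)$. By~\eqref{eq:split}, $\rho W\ge\min(4R,C-\rho')$. So the answer is not too small. It can be too large only if $C\le R$, which we now assume.

An optimal splitting stays within $R$ of its initial diagonal. Rounding it gives a sequence from $0$ to $q^*$ along which $\sum_ic_i\le C+2B\rho'\le2R$. For each child, the smallest scale $R'\ge\max(2c_i,\rho)$ yields a candidate. This candidate, multiplied by $\rho$, is at most $(1+8\eps_{h-1})c_i+2\rho'$. (If $R'=\rho=1$, then $c_i=0$ and the candidate is $0$.) Hence $\rho W\le C+8\eps_{h-1}R+O(R/M)$. Theorem~\ref{thm:psl} adds $O(R/M)$, and the lemma follows for large $C_0$.
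\end{proof}

\subsection{The preprocessing phase}\label{sub:index}

Fix $k$, and put $k_h=4^{D-h}k=\Oh(k)$. Define \emph{tolerances} by $\tau_{\rm root}=k$ and $\tau_{v_i}=\tau_vu_i/(2M)$, where $u_i$ comes from the coins of $v$. A pair $(v,R)$ at height $h$ is \emph{eligible} if $R\le\min(k_h,M|X_v|)$. It is \emph{active} if also $R\ge\tau_v$. Since $SD=O(\log n/\log M)$, Markov's inequality gives
\begin{equation}\label{eq:active}
\Pr[(v,R)\text{ is active}]\le(R/k)(2M\Gamma)^D=\Oh(R/k).
\end{equation}

For each $R$ choose \emph{$R$-marks} in the text, so that every position is within $R/M$ of a mark and marks are $\Omega(R/M)$ apart. A \emph{cell} is a question $(v,R,a,b)$ in which $(v,R)$ is eligible, $a$ and $b$ are $R$-marks, and
\begin{equation}\label{eq:cell}
|a-\ell_v|\le3Mk_h,\qquad\bigl|b-a-|X_v|\bigr|\le2R.
\end{equation}
A cell is active if its pair is. It is \emph{near} a position $x$ if the interval between $a$ and $b$ comes within $2R$ of $x$.

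\begin{lemma}[Few active cells]\label{lem:few}
Each of the following has expectation $\Oh(1)$:
\begin{enumerate}
\item the number of active cells of a fixed node;
\item the number of active cells near a fixed position $x$;
\item the number of active pairs $(v,R)$ with $X_v$ within distance $4Mk_h$ of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $h$ and $R$, and put $\ell=\beta^h$. An eligible pair has $\Oh(k/R)$ cells, so the first item follows from~\eqref{eq:active}.

There are $\Oh(1+k/\ell)$ nodes within distance $4Mk_h$ of $x$, and only these have cells near $x$. Eligibility implies $R=\Oh(\min(k,\ell))$. In a cell near $x$, the mark $a$ is confined to a range of length $\Oh(\min(k,\ell))$, and then $b$ has $O(M)$ choices. So each of these nodes contributes $\Oh(\min(k,\ell)/R)$ to either count when it is active. By~\eqref{eq:active} the expected total is $\Oh\bigl((1+k/\ell)\min(k,\ell)/k\bigr)=\Oh(1)$.
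\end{proof}

Call a question \emph{admissible} if $R\le k_h$ and $|a-\ell_v|\le2Mk_h$. Moving the endpoints of a nontrivial admissible question to the nearest marks gives a cell, and changes the value by at most $2R/M$. When \Combine\ runs on a cell, it asks only admissible questions. If the cell is active, then the nontrivial ones belong to active pairs.

The \emph{$k$-index} of $X$ uses $X$ itself as the text. It stores the output of \Combine\ for every active cell. It is built bottom-up, and nontrivial questions are answered by rounding them to cells. By Lemma~\ref{lem:few} this takes expected time $\Oh(n)$. We build the $k$-index for every $k$. We also store Karp--Rabin fingerprints of all fragments of length $2^e$, for every $e$, and a copy of them sorted by fingerprint and then by position.

\paragraph{Correctness:}
For the analysis, evaluate \emph{all} cells by the same rules, whether or not they are active. The output for a cell of $v$ then depends only on coins in the subtree of $v$. So the answers at the children of $v$ are independent of the coins of $v$, and Lemma~\ref{lem:combine} applies. By induction on the height and a union bound, w.h.p.\ all answers are correct. The real algorithm computes the same numbers for the active cells, because it never reads any others.

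\subsection{Query phase algorithm}\label{sub:query}

We compute a $k$-estimate in two steps.

\subsubsection*{A: Parsing $Y$}
We use a primitive $\textsc{Find}(j,e)$. It may return a shift $d$ with $|d|\le Mk$ and $Y[j..j+2^e)=X[j+d..j+d+2^e)$. It must return one if there is such a shift with $|d|\le k$. A binary search in the sorted fingerprints implements it w.h.p.

Cut $Y$ into \emph{phrases} from left to right. At position $j$, take the largest $e$ for which \textsc{Find} succeeds, and record the shift. If there is none, take a single character.

If $\ED(X,Y)\le k$, then $Y$ consists of at most $k$ single characters and at most $k+1$ fragments copied from $X$ with shift at most $k$. A phrase that starts in such a fragment covers at least half of its remainder. So there are at most $10k\log n$ phrases. If we exceed this number, or if the lengths differ by more than $k$, we return $k$. Otherwise we regard the two paddings of $Y$ as two more phrases, with shifts $0$ and $|X|-|Y|$.

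\subsubsection*{B: Answering questions about $Y$}
We ask $(\text{root},k,0,|Y|)$ with text $Y$. A nontrivial question $(v,R,a,b)$ is handled as follows.
\begin{itemize}
\item If $[a..b)$ lies inside a phrase with shift $d$, return the index's answer to $(v,R,a+d,b+d)$.
\item Otherwise round the question to a cell and run \Combine\ recursively. Store the result, so that no cell is evaluated twice.
\end{itemize}

\paragraph{Approximation:}
A question asked at height $h$ has $|a-\ell_v|\le\sum_{h'>h}2k_{h'}\le k_h$. So the shifted question is admissible, and it has the same value. The correctness argument of Subsection~\ref{sub:index} applies without change. W.h.p.\ the root's answer has error at most $k/(2\sqrt M)$.

\paragraph{Complexity:}
Every cell that we evaluate is active and near a phrase boundary. The phrases do not depend on the coins of the tree. By Lemma~\ref{lem:few} the expected time is $\Oh(k)$, whatever the distance is.

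\medskip
Trying $k=1,2,4,\dots$ until Claim~\ref{claim:thr} applies proves Theorem~\ref{thm:two}. \qed

\section{Dynamic Edit Distance}\label{sec:dynamic}

\begin{theorem}[Dynamic edit distance]\label{thm:dynamic}
Let $X$ and $Y$ be strings of length at most $n$ that undergo insertions, deletions and substitutions chosen by an oblivious adversary. After $\Oh(n)$ expected initialization time, an estimate of $\ED(X,Y)$ can be maintained in $\Oh(1)=n^{o(1)}$ amortized expected time per update. After each update the estimate is accurate w.h.p.
\end{theorem}

\paragraph{High level idea}
One insertion changes the relative position of $X$ and $Y$ everywhere after it. A stored comparison of $X$ with $Y$ would therefore drift out of range. The $k$-index compares $X$ only with nearby parts of itself, so an update affects it locally. A query at threshold $k$ costs $\Oh(k)$, and its result stays useful for $k/M$ updates.

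We run the following steps for every power of two $k\le4n$, and we restart everything after every $n$ updates.

\subsubsection*{Step A: Maintaining the tree and the marks}
An inserted character joins the height-one node of a neighbor. When a node of height $h$ has received $\lceil\beta^{h-1}/4\rceil$ updates since it was last built, we rebuild its subtree, including all coins and cells. This keeps the sizes $\Theta(\beta^h)$ and the degrees at most $3\beta\le B$. By Lemma~\ref{lem:few}, a rebuild takes expected time $\Oh(\beta^h)$, which is $\Oh(1)$ per update.

Marks move with the text. We keep their spacing by adding or removing $O(1)$ $R$-marks within distance $R$ of each update. Cells are addressed by their marks, not by numerical positions. Balanced search trees give the current positions of nodes and marks in $O(\log n)$ time. They also list the active pairs of each height and scale in order of position.

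\subsubsection*{Step B: Repairing the index}
Suppose that $X$ changes at position $x$. Working bottom-up, we do the following.
\begin{itemize}
\item At each node that contains $x$, recompute all active cells.
\item At each other active pair within distance $4Mk_h$ of $x$, recompute, create or discard the cells near $x$.
\item At these pairs $a-\ell_v$ changes by at most one for each mark $a$. Create or discard the $O(M)$ cells that enter or leave the range~\eqref{eq:cell} as a result.
\end{itemize}
The three items of Lemma~\ref{lem:few} bound the expected time by $\Oh(1)$. Every other cell still compares the same two strings, so its stored answer remains valid. Updates to $Y$ do not affect the index.

For correctness, consider again the process that maintains all cells. The shape of the tree, the marks and the times of recomputation depend only on the update sequence. So a stored answer at $v$ still depends only on coins in the subtree of $v$, and Lemma~\ref{lem:combine} applies to each recomputation. There are $n^{O(1)}$ recomputations between restarts, so w.h.p.\ all of them succeed.

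\subsubsection*{Step C: Supporting \textsc{Find}}
We use two known data structures. Both take polylogarithmic time per character edit and per query.
\begin{itemize}
\item Dynamic strings~\cite{CKW20,KK22} return the longest common prefix of two fragments of the stored strings. They also find the occurrences of one fragment in another that is less than twice as long, as an arithmetic progression.
\item The dynamic suffix array~\cite{KK22} returns the starting position of the $i$-th smallest suffix of a string.
\end{itemize}
If $2^e\ge4k$, one query of the first structure searches for $Y[j..j+2^e)$ in $X[j-k..j+2^e+k)$.

For shorter patterns, divide $X$ into blocks of length $\Theta(k)$. Keep a dynamic suffix array for every run of $O(1)$ consecutive blocks, so that each fragment of length $6k$ lies in one run. To answer \textsc{Find}, binary search in the suffix array of the run that covers $X[j-k..j+5k)$, comparing by longest common prefix queries. Any occurrence found has shift $O(k)$. A block is split or merged only after $\Omega(k)$ updates, and this pays for rebuilding the $O(1)$ affected suffix arrays.

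\subsubsection*{Completing the proof of Theorem~\ref{thm:dynamic}}
After every $\lceil k/M\rceil$ updates, run the query algorithm of Subsection~\ref{sub:query} at threshold $k$. This schedule does not depend on the coins, and its amortized expected cost is $\Oh(1)$. An update changes the distance by at most one. So the latest result has error at most $k/(2\sqrt M)+k/M$, and it is a $k$-estimate for the current strings. After each update, apply Claim~\ref{claim:thr} to the least $k$ with $E_k\le3k/4$. \qed

\section{Preprocessing a Single String}\label{sec:one}

\begin{theorem}[One preprocessed string]\label{thm:one}
A string $Y$ can be preprocessed in polynomial time so that, given the length of a string $X$ and random access to it, an accurate estimate can be computed w.h.p.\ in expected time $\Oh(n/k+k)$, where $k=1+\ED(X,Y)$.
\end{theorem}
\begin{proof}
We first compute a $k$-estimate for a given threshold $k$. We use the tree over $X$, with text $Y$. Its shape depends only on $|X|$, so we can prepare it for every possible length.

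\emph{Preprocessing.} Store the exact distances between all pairs of fragments of the padded string $Y$. Only $\Oh(n)$ padding symbols matter. For each eligible pair $(v,R)$, sample each position of $X_v$ with probability $\min(1,CM\log n/R)$, for a large constant $C$. As in~\cite{GRS20}, read $Y$ at these positions shifted by $d$, for every $|d|\le k$. Store the resulting strings in a trie.

\emph{Query.} Ask $(\text{root},k,0,|Y|)$. When a pair $(v,R)$ first occurs in a nontrivial question, read $X$ at its sampled positions and search the trie. Suppose a shift $d$ is found. Then w.h.p.\ $X_v$ is within Hamming distance $R/M$ of the fragment of $Y$ at $\ell_v+d$, and the stored distances answer all questions of this pair correctly. If no shift is found, round each question to a cell and run \Combine, storing the results. Correctness follows as in Subsection~\ref{sub:index}.

\emph{Complexity.} By~\eqref{eq:active}, reading the samples takes expected time
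\[ \sum_{v,R}\Oh(R/k)\cdot\Oh(|X_v|/R)=\Oh(n/k). \]
Suppose $\ED(X,Y)\le k$. Then at most $k$ nodes of each height have no exact match in $Y$ with shift at most $k$. Only these nodes run \Combine, so by Lemma~\ref{lem:few} the total expected time is $\Oh(n/k+k)$. Make $O(\log n)$ independent attempts, stopping each after twice this bound. If one finishes, return its result. If none does, then w.h.p.\ $\ED(X,Y)>k$, and we return $k$.

Finally, start from a threshold near $\sqrt n$, and double or halve it until Claim~\ref{claim:thr} applies. W.h.p.\ all thresholds tried lie between $\Theta(\sqrt n)$ and $\Theta(1+\ED(X,Y))$, which gives the stated time.
\end{proof}

\section{Hardness}\label{sec:hard}

We use SETH for randomized algorithms: for every $\delta>0$ there is a clause width for which satisfiability on $N$ variables cannot be decided in time $O(2^{(1-\delta)N})$.

\begin{theorem}[Hardness of approximation with preprocessing]\label{thm:hard}
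There is an absolute constant $\eps>0$ for which SETH implies the following. For no constants $C\ge1$ and $0<\delta<1$ is there a randomized algorithm that preprocesses strings of length $n$ separately in time $O(n^C)$, and then $(1+\eps)$-approximates their edit distance in time $O(n^{1-\delta})$ with probability $2/3$.
\end{theorem}

The hard instances have distance $\Theta(n)$. Appending a common suffix therefore rules out query time $O(k^{1-\delta})$ for $k=\Theta(n^b)$, for every constant $0<b\le1$.

In the reduction, Alice and Bob each hold part of an assignment and each build one string. The alignment plays the role of a prover. It sends the rest of the assignment, and then two proofs, as shifts at three nested scales.

\subsubsection*{Messages as shifts}
Fix an integer $w\ge1$ and put $W=2^w+1$. Cut a message $z$ into $r$ groups of $w$ bits. Let $\langle z\rangle<W^r$ be the integer with these groups as its base-$W$ digits. For integers $i,j\ge0$ with digits $i_t,j_t$, let $\dec(i,j)$ be the message whose $t$-th group is
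\[ \bigl(j_t-i_t-\mathbf 1[j_{t-1}<i_{t-1}]\bigr)\bmod W. \]
We omit the indicator for the lowest digit, and read the value $W-1$ as $0$.

No digit of $\langle z\rangle$ equals $W-1$. So in the addition $j=i+\langle z\rangle$, digit $t$ produces a carry exactly when $j_t<i_t$. Hence $\dec(i,i+\langle z\rangle)=z$. Each bit of $\dec(i,j)$ depends on only two digits of $i$ and two of $j$. The \emph{index range} for such messages is $[0,NW^r)$. Any shift $\langle z\rangle$ moves at most a $1/N$ fraction of it out of range.

\subsubsection*{A verifier with constantly many queries}
By the sparsification lemma~\cite{IPZ01}, it suffices to consider a formula $\varphi$ of constant width with $N$ variables and $O(N)$ clauses. Put $\mu=1/(10C)$. Split the variables into $x,y,z$, with $|z|=\mu N$ and $|x|=|y|$. Encode $z$ with a constant $w$ such that $\log(2^w+1)<(1+\delta)w$, and let $I_1$ be its index range.

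Suppose Alice knows $(x,i_1)$ and Bob knows $(y,j_1)$. Each clause of $\varphi(x,y,\dec(i_1,j_1))$ depends on $O(1)$ symbols of each party. Create a coordinate for each clause and each setting of Alice's symbols. Alice puts a $1$ at her actual setting. Bob puts a $1$ at the settings that, together with his symbols, falsify the clause. The formula holds exactly when these two $0/1$ vectors are orthogonal.

Following~\cite{AW09}, arrange the vectors as $h\times h$ matrices with $h=O(\sqrt N)$. Let $\F$ be a prime field of size between $N$ and $2N$. Interpolate the rows at the points $1,\dots,h$ by polynomials $A_1,\dots,A_h$ and $B_1,\dots,B_h$ of degree below $h$. If the vectors are orthogonal, then some polynomial $g$ of degree below $h$ satisfies
\begin{equation}\label{eq:aw}
\sum_{e=1}^hA_e(\zeta)B_e(\zeta)=g(\zeta)\prod_{e=1}^h(\zeta-e)
\end{equation}
for all $\zeta\in\F$. If they are not, then each such $g$ satisfies~\eqref{eq:aw} for at most $2h$ values $\zeta$.

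We use two known results.
\begin{itemize}
\item There is a systematic binary code $\Enc$ with constant rate, constant relative distance $\Delta$, and linear-size encoding circuits~\cite{Spi96}.
\item For every constant $\delta_0>0$, circuits of size $s$ have a polynomial-time PCP of proximity with $O(\log s)$ random bits, $O(1)$ nonadaptive queries to the input and the proof, and proof length $s^{1+o(1)}$~\cite{BGHSV06}. An input that satisfies the circuit has a proof that is always accepted. An input that is $\delta_0$-far from all satisfying inputs is accepted with probability at most $1/2$, whatever the proof.
\end{itemize}

For each $\zeta$ consider a circuit that takes three words of equal length. It checks that they encode three vectors in $\F^h$. It reads these as $(A_e(\zeta))_e$, $(B_e(\zeta))_e$ and the coefficients of $g$, and it checks~\eqref{eq:aw}. Its size is $N^{1/2+o(1)}$. Apply the PCP of proximity with $\delta_0=\Delta/10$. We may assume that it has the same number $m=N^{O(1)}$ of random strings for every $\zeta$.

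Alice and Bob supply the first two words honestly. The third word is $\dec(i_2,j_2)$ and the proof is $\dec(i_3,j_3)$, both with $w=1$. Here Alice knows $i_2,i_3$ and Bob knows $j_2,j_3$. The index ranges $I_2,I_3$ have size $2^{o(N)}$. For a fixed $\zeta$ and random string, the decision depends on $O(1)$ symbols of each party. We call these the party's \emph{view}. The number $q\ge2$ of possible views is an absolute constant.

Suppose that $\varphi(x,y,\dec(i_1,j_1))$ is false, and fix $i_2,j_2$. If the three words are $\delta_0$-close to a satisfying input, then each is within relative distance $3\delta_0<\Delta/2$ of the corresponding codeword. So that input consists of the honest first two words and of an encoding of a polynomial $g$ that does not depend on $\zeta$. Thus there are at most $2h$ such values $\zeta$. We call them \emph{lucky} for $(i_1,i_2,j_1,j_2)$. For every other $\zeta$, at most $m/2$ random strings accept, whatever $i_3$ and $j_3$ are.

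\subsubsection*{The strings}
Alice's string $X^x$ has one block for each $(i_1,i_2,\zeta,i_3)\in I_1\times I_2\times\F\times I_3$, in lexicographic order. Bob's string $Y^y$ has one block for each $(j_1,j_2,\zeta,j_3)$ in the same way. A block has $mq$ positions $(r,e)$, where $r$ is a random string and $e$ is a possible view of Alice.
\begin{itemize}
\item Alice writes the letter $(\zeta,r,e)$ if $e$ is her actual view, and the letter $\mathtt a$ otherwise.
\item Bob writes the letter $(\zeta,r,e)$ if the verifier accepts on $e$ and his view, and the letter $\mathtt b$ otherwise.
\end{itemize}
A block of Alice and a block of Bob share a letter only if they have the same $\zeta$, and only at the same offset. If they have the same $\zeta$, the number of shared letters is the number of accepting random strings. Both strings have length $n\le2^{(1+\delta)\mu N}$ for large $N$.

\begin{lemma}[Completeness]\label{lem:complete}
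If $\varphi(x,y,z)$ holds for some $z$, then $\ED(X^x,Y^y)\le(1-1/q+o(1))n$.
\end{lemma}
\begin{proof}
Align the block $(i_1,i_2,\zeta,i_3)$ with the block
\[ (i_1+\langle z\rangle,\ i_2+\langle\Enc(g)\rangle,\ \zeta,\ i_3+\langle\Pi\rangle). \]
Here the correct polynomial $g$ depends only on $i_1$, and the correct proof $\Pi$ depends only on $(i_1,\zeta)$. So the map preserves order. It is defined on all but a $3/N$ fraction of the blocks, and each aligned pair agrees in $m$ of its $mq$ positions.
\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\varphi(x,y,z)$ fails for every $z$, then $\ED(X^x,Y^y)\ge(1-1/(2q)-o(1))n$.
\end{lemma}
\begin{proof}
Split an optimal alignment at the boundaries of Alice's blocks. Suppose a block has matched letters in two different blocks of Bob. Matched letters have equal offsets, so at least $mq$ insertions lie between these matches.

Any other block has its matched letters in at most one block of Bob. It costs at least $mq-m/2$, unless the two blocks have the same $\zeta$ and this value is lucky.

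The alignment is monotone, so at most $2|I_1||I_2|$ tuples $(i_1,i_2,j_1,j_2)$ occur among its matches. Each tuple accounts for at most $2h|I_3|$ blocks of Alice with a lucky value. These form at most a $4h/|\F|=o(1)$ fraction of her blocks.
\end{proof}

\subsubsection*{Completing the proof of Theorem~\ref{thm:hard}}
Put $\eps=1/(3q)$. A $(1+\eps)$-approximation distinguishes the cases of Lemmas~\ref{lem:complete} and~\ref{lem:sound}. Suppose the algorithm in the theorem exists. Build and preprocess all strings $X^x$ and $Y^y$, with $O(N)$ independent repetitions to reduce the error. This takes time $2^{N/2}n^CN^{O(1)}=O(2^{0.9N})$. Then query all pairs $(x,y)$, in time
\[ 2^{(1-\mu)N}\,n^{1-\delta}\,N^{O(1)}\le2^{(1-\mu\delta^2)N}N^{O(1)}. \]
This decides whether $\varphi$ is satisfiable. The saving in the exponent does not depend on the clause width, which contradicts SETH. \qed

\end{document}
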